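\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\newcommand{\cqfd}{\hfill$\Box$\medskip}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}

\title{Convergence to the Lamb--Oseen vortex for barotropic viscous fluids with arbitrary circulation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the large time behavior of a two-dimensional viscous compressible barotropic fluid, in the plane or around an obstacle, when the velocity has a nonzero circulation at infinity and therefore an infinite energy. We construct global weak solutions for all finite energy perturbations of a vortex, and we prove that every weak solution satisfying the energy inequality converges to the Lamb--Oseen vortex with the same circulation. Neither the circulation nor the perturbation is small, the density may vanish or be unbounded, and any adiabatic exponent $\gamma>1$ is allowed. The proof uses a pressure multiplier, similar to the corrector in the effective velocity of \cite{Ha}, above a frequency threshold which decreases with time. We conclude by applying the argument to incompressible exterior flows, where it removes the smallness of the circulation required in \cite{GM,IKL}.
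\end{abstract}

\section{Introduction}
We consider a planar viscous barotropic fluid, governed by the equations
\begin{equation}
\begin{cases}
\p_t\rho+\dv(\rho u)=0,\\
\p_t(\rho u)+\dv(\rho u\otimes u)-\dv S(u)+\n P(\rho)=0,\\
u_{|\p\Omega}=0,\qquad(\rho,\rho u)_{|t=0}=(\rho_0,m_0).
\end{cases}
\label{CNS}
\end{equation}
The unknowns are the density $\rho\geq0$ and the velocity $u\in\R^2$. The pressure is $P(\rho)=a\rho^\gamma$ with $a>0$ and $\gamma>1$, and $S(u)=\mu\n u+(\mu+\lambda)(\dv u)I$ with $\mu>0$ and $\mu+\lambda\geq0$. The fluid fills a connected open set $\Omega=\R^2\setminus K$, where the obstacle $K$ is either empty or the closure of a smooth bounded open set. At infinity, $\rho$ tends to $1$ and $u$ to $0$.

Global weak solutions with large data go back to Lions \cite{L} and to Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}, and their convergence to static states was studied in \cite{FP}. Near a constant state, global solutions were obtained by Matsumura and Nishida \cite{MN} for smooth data, by Hoff \cite{Ho} for discontinuous data, and in critical spaces by Danchin \cite{D}, Charve and Danchin \cite{CD}, Chen, Miao and Zhang \cite{CMZ} and Haspot \cite{Ha}. Hoff and Zumbrun \cite{HZ} described the asymptotic profiles of small solutions. Recent two-dimensional results include large data at small Mach number \cite{Fu}, scaling invariant smallness conditions with vacuum \cite{WW}, and uniqueness with bounded density \cite{PV}. All these works deal with flows of finite energy. In the plane this is a strong restriction. A localized vorticity of integral $\alpha$ creates a velocity of size $|\alpha|/(2\pi|x|)$ at infinity, so the energy is finite only if the circulation $\alpha$ vanishes.

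The expected behavior for $\alpha\neq0$ is suggested by the incompressible equations
$$\p_tu+u\cdot\n u-\mu\Delta u+\n\pi=0,\qquad\dv u=0,\leqno{(NS)}$$
and by their self-similar solution, the Lamb--Oseen vortex
$$\Theta(t,x)=\frac{\alpha}{2\pi}\frac{x^\perp}{|x|^2}\Big(1-e^{-\frac{|x|^2}{4\mu t}}\Big),\qquad\curl\Theta=\frac{\alpha}{4\pi\mu t}e^{-\frac{|x|^2}{4\mu t}}.$$
After the works of Giga and Kambe \cite{GK} and Carpio \cite{Ca} on small circulations, Gallay and Wayne \cite{GW} proved that $\Theta$ attracts all solutions of $(NS)$ in $\R^2$ with integrable vorticity of integral $\alpha$. Their proof relies on the maximum principle and on an entropy for the vorticity equation. Both tools are lost when a wall or a variable density creates vorticity. In exterior domains, Iftimie, Karch and Lacave \cite{IKL} and Gallay and Maekawa \cite{GM} obtained the convergence for small $|\alpha|$. Rodrigues proved the local stability of $\Theta$ for weakly inhomogeneous incompressible fluids in $\R^2$ \cite{R1}. For the compressible system, the closest result is also due to Rodrigues \cite{R2}, who identified vortex-like profiles for small solutions of finite energy, hence of zero circulation. To our knowledge, the convergence of compressible flows to $\Theta$ was open for $\alpha\neq0$.

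The purpose of this article is to prove it with no smallness assumption. Observe that the transformation
\begin{equation}
\rho^T(t,x)=\rho(Tt,\sqrt Tx),\qquad u^T(t,x)=\sqrt T\,u(Tt,\sqrt Tx)
\label{scaling}
\end{equation}
leaves $\Theta$ invariant, multiplies the pressure by $T$ in (\ref{CNS}), and shrinks the obstacle. The large time limit is thus a low Mach number limit whose initial vorticity is a Dirac mass.

We fix an open ball $B\supset K$ centered at the origin, and a radial function $\zeta\in C_c^\infty(B)$ equal to $1$ near $K$. If $K=\emptyset$ we take $\zeta=0$. We always extend $(\rho,u)$ by $(1,0)$ on $K$.
\begin{definition}
Let $m=\rho u$ and $H(\rho)=\frac{a}{\gamma-1}\big(\rho^\gamma-1-\gamma(\rho-1)\big)$. For $\tau\geq1$ we set $U_\tau(t)=(1-\zeta)\Theta(t+\tau)$, $w_\tau=u-U_\tau$ and
$$
\begin{aligned}
E_\tau(t)&=\int_\Omega\Big(\frac{|m-\rho U_\tau|^2}{2\rho}+H(\rho)\Big)dx,\\
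F_\tau(t)&=E_\tau(t)+\int_0^t\!\!\int_\Omega\Big(S(u):\n w_\tau+\rho w_\tau\cdot(\p_tU_\tau+u\cdot\n U_\tau)\Big)dx\,dt'.
\end{aligned}
$$
Here $|z|^2/0$ means $0$ if $z=0$ and $+\infty$ otherwise. The index is omitted when $\tau=1$.
\end{definition}
The field $U_\tau$ is divergence free, and $E_\tau$ is a relative energy in the sense of \cite{FJN}. For smooth solutions $F$ is constant in time.
\begin{definition}
\label{weak}
A weak solution of (\ref{CNS}) with circulation $\alpha$ is a pair $(\rho,u)$ with the following properties.
\begin{enumerate}
\item $\rho$ and $m$ are weakly continuous on $[0,\infty)$ with values in $L^\gamma_{loc}(\overline\Omega)$ and $L^{\frac{2\gamma}{\gamma+1}}_{loc}(\overline\Omega)$, and take the initial data. Moreover $E$ is locally bounded, $w\in L^2_{loc}([0,\infty);H^1_0(\Omega))$, and $P(\rho)\in L^{r_0}_{loc}([0,\infty)\times\overline\Omega)$ for some $r_0>1$.
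\item The momentum equation holds in $\mathcal D'((0,\infty)\times\Omega)$. The mass equation holds in $\mathcal D'((0,\infty)\times\R^2)$, and so does
\begin{equation}
\p_tb(\rho)+\dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dv u=0
\label{renorm}
\end{equation}
for every $b\in C^1([0,\infty))$ which is constant for large $\rho$.
\item For $s=0$ and for almost every $s>0$ (we call these times good),
\begin{equation}
F(t)\leq F(s)+\frac1{1+s}\qquad\mbox{for all }t\geq s.
\label{EI}
\end{equation}
\end{enumerate}
\end{definition}
Our main result is the following.
\begin{theorem}
\label{theo1}
Let $\alpha\in\R$, $\gamma>1$, and let $(\rho_0,m_0)$ satisfy $\rho_0\geq0$ and $E(0)<\infty$. Then (\ref{CNS}) has a global weak solution with circulation $\alpha$. Moreover, every such solution satisfies
\begin{equation}
\lim_{t\to\infty}\int_\Omega\Big(\frac{|m(t)-\rho(t)\Theta(t)|^2}{2\rho(t)}+H(\rho(t))\Big)dx=0
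\label{conv1}
\end{equation}
and
\begin{equation}
\lim_{T\to\infty}\int_T^{2T}\|\n(u-\Theta)(t)\|_{L^2(\Omega)}^2\,dt=0.
\label{conv2}
\end{equation}
\end{theorem}
\begin{remark}
The norms in (\ref{conv1}) and (\ref{conv2}) are invariant under (\ref{scaling}), and $\int_T^{2T}\|\n\Theta\|^2_{L^2(\R^2)}dt=\alpha^2\log2/(8\pi\mu)$. So the vortex is indeed the leading term when $\alpha\neq0$. In $\R^2$ the theorem covers, for instance, any bounded $\rho_0\geq0$ with $\rho_0-1\in L^2$, together with the velocity generated by any bounded compactly supported vorticity.
\end{remark}
\begin{remark}
The usual energy inequality is (\ref{EI}) without its last term, so the theorem applies to all solutions which satisfy it. The extra term enlarges the class and makes existence in an unbounded domain easy to obtain. We claim neither uniqueness nor a rate of convergence.
\end{remark}

The main difficulty is to bound $E$ uniformly in time. Since $|\n\Theta|\leq C|\alpha|/t$, Gronwall's lemma only gives a power of $t$, and an argument from \cite{GM} improves this to $\log t$. The logarithmic bound provides many intervals $[T,2T]$ on which the dissipation is of order one. We show that on such an interval the energy must fall from a level $M$ to a level $M^{2/3}$. For this, the dissipation has to control the potential energy as well as the kinetic energy, although the density has no diffusion. Low frequencies are treated by a hyperbolic $L^2$ estimate, and high frequencies through a pressure multiplier, similar to the corrector in the effective velocity of Haspot \cite{Ha}, which reveals a damping of the density.

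Theorem \ref{theo1} gives the behavior of the vorticity and of the total dissipation.
\begin{corollary}
\label{cor1}
Under the assumptions of theorem \ref{theo1}, for $2\leq\ell<\infty$ and $T\to\infty$,
$$\int_T^{2T}\Big(T^{-\frac2\ell}\|u-\Theta\|^2_{L^\ell(\Omega)}+\|\curl u-\curl\Theta\|^2_{L^2(\Omega)}+\|\dv u\|^2_{L^2(\Omega)}\Big)dt\to0,$$
and $\displaystyle\int_0^T\!\!\int_\Omega S(u):\n u\,dx\,dt=\frac{\alpha^2}{8\pi}\log T+o(\log T)$.
\end{corollary}
The proof also applies to $(NS)$. Let $L^2_\sigma(\Omega)$ be the closure in $L^2(\Omega)$ of the smooth, compactly supported, divergence free fields.
\begin{corollary}
\label{cor2}
Let $\alpha\in\R$ and $u_0\in U(0)+L^2_\sigma(\Omega)$. Let $u$ be the solution of $(NS)$ in $\Omega$, with the no-slip condition, such that $u-U\in C([0,\infty);L^2_\sigma)\cap L^2_{loc}([0,\infty);H^1_0)$. Then $\|u(t)-\Theta(t)\|_{L^2(\Omega)}\to0$ as $t\to\infty$, and (\ref{conv2}) holds.
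\end{corollary}
\begin{remark}
When $K\neq\emptyset$, the results of \cite{GM,IKL} require $|\alpha|$ to be small, and we know of no earlier result for large circulations. On the other hand, \cite{GM} gives a rate of convergence for localized perturbations.
\end{remark}

Section \ref{section2} contains the notation and the basic tools. Section \ref{section3} deals with the energy and momentum balances. Theorem \ref{theo1} is proved in section \ref{section4} and the corollaries in section \ref{section5}. Two technical lemmas are proved in the appendix.

\section{Notation and basic tools}
\label{section2}
We write $\|\cdot\|$ for the norm of $L^2(\R^2)$, and space integrals are over $\R^2$ unless otherwise stated. Constants $C$ may depend on $\Omega$, $\zeta$, $\alpha$, the coefficients of the system, the Lebesgue exponents involved, and an upper bound for $E(0)$. We set $c^2=a\gamma$ and
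$$q=\rho-1,\qquad p=P(\rho)-P(1)=c^2q+(\gamma-1)H(\rho),\qquad n=m-\Theta(t+1).$$
We fix $r\in(1,\frac43]$ with $r<\gamma$, and we put $Y=L^2+L^r$ and $Y'=L^2\cap L^{r'}$. Note that $r'\geq4$ and $Y\subset L^1+L^2$.

\subsection{The vortex and the energy}
The field $\Theta$ solves $\p_t\Theta=\mu\Delta\Theta$, and $\Theta\cdot\n\Theta$ is a gradient. With $d=|x|+\sqrt{t+\tau}$, the explicit formula gives
\begin{equation}
|U_\tau|\leq C|x|d^{-2},\qquad|\n U_\tau|\leq Cd^{-2},\qquad|\p_tU_\tau|\leq Cd^{-3},
\label{Ubound}
\end{equation}
and the same bounds hold for $\Theta(t+\tau)$. The difference $U-U_\tau$ is a Schwartz function of $x$. Frullani's integral gives the first of the following estimates, and the second is immediate:
\begin{equation}
\|U-U_\tau\|^2\leq\frac{\alpha^2}{4\pi}\log\frac{t+\tau}{t+1},\qquad
\|U(t)-\Theta(t)\|_{H^1\cap L^\infty}\leq\frac Ct\quad(t\geq1).
\label{Udiff}
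\end{equation}
The function $H$ is comparable to $q^2$ for $\rho\leq2$ and to $\rho^\gamma$ for $\rho\geq2$. Hence
\begin{equation}
\rho\leq C(1+H),\qquad|q|\leq C(\sqrt H+H),\qquad\|(q,n)\|_{L^1+L^2}\leq C(1+E),
\label{Hbound}
\end{equation}
where for the last bound we write $n=(m-\rho U)+qU-\zeta\Theta(t+1)$. The set $\{\rho<\frac12\}$ has measure at most $CE$. Ladyzhenskaya's inequality then gives $\|w\|^2\leq4E+CE^{1/2}\|w\|\,\|\n w\|$, so that
\begin{equation}
\|w\|^2\leq CE\,(1+\|\n w\|^2).
\label{wL2}
\end{equation}
If $K\neq\emptyset$, then $u$ vanishes on a fixed part of $B$, and the Sobolev--Poincar\'e inequality gives
\begin{equation}
\|\rho u\|_{L^r(B)}\leq C(1+E)\|\n u\|,\qquad\|\rho|u|^2\|_{L^r(B)}\leq C(1+E)\|\n u\|^2.
\label{local}
\end{equation}

\subsection{Low and high frequencies}
For $g>0$, let $\Pi_g$ be the Fourier projector on $\{|\xi|\leq g\}$. For $g\leq1$ it is uniformly bounded from $L^1+L^2$ to $L^2$. By (\ref{Hbound}) and dominated convergence,
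$$\eta(g):=\|\Pi_g(q,n)(0)\|\quad\mbox{is bounded by $C$ on $(0,1]$ and tends to $0$ as $g\to0$.}$$
Let $\chi$ be a smooth radial function with values in $[0,1]$, supported in the open unit ball and equal to $1$ near $0$. We set
$$\cG=\n\Delta^{-1}\big(1-\chi(D/g)\big).$$
The Calder\'on--Zygmund and Gagliardo--Nirenberg inequalities give, for $2\leq\ell<\infty$ and uniformly in $g$,
\begin{equation}
\|\n\cG f\|_{L^\ell}\leq C\|f\|_{L^\ell},\qquad\|\cG\dv f\|_{L^\ell}\leq C\|f\|_{L^\ell},\qquad\|\cG f\|_{L^\ell}\leq Cg^{-2/\ell}\|f\|.
\label{Gbound}
\end{equation}
We denote by $\mathbb P$ the Leray projector of $\R^2$, and $\mathbb Q=I-\mathbb P$.

\subsection{Correction of test functions near the obstacle}
If $K=\emptyset$ we set $\cC=0$ and $\tilde p=p$. Otherwise let $\Omega_0=B\setminus K$, and let $\mathcal B$ be the Bogovskii operator of $\Omega_0$, preceded by the subtraction of the mean. For $1<\ell<\infty$ it is bounded from $L^\ell(\Omega_0)$ to $W^{1,\ell}_0(\Omega_0)$ and from $(W^{1,\ell'}(\Omega_0))'$ to $L^\ell(\Omega_0)$. Moreover $\dv\mathcal Bf$ equals $f$ minus its mean (see the appendix of \cite{FN}). In the spirit of Tartar's restriction operator \cite{Ta}, we define
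$$\cC\phi=\zeta\phi-\mathcal B\big[\dv(\zeta\phi)_{|\Omega_0}\big],\qquad\tilde p=p+\frac{1_K}{|\Omega_0|}\int_{\Omega_0}p.$$
Then $\cC\phi$ is supported in $\overline B$, the field $\phi-\cC\phi$ vanishes on $K$, and $\dv\cC\phi=-|\Omega_0|^{-1}\int_K\dv\phi$ on $\Omega_0$. Consequently
\begin{equation}
\|\cC\phi\|_{W^{1,\ell}}\leq C\|\phi\|_{W^{1,\ell}(B)},\qquad\int_\Omega p\,\dv(\phi-\cC\phi)=\int\tilde p\,\dv\phi.
\label{Cbound}
\end{equation}
We also have $\|\tilde p-c^2q\|_{L^1}\leq C(1+E)$.

\section{The energy and momentum balances}
\label{section3}
In this section $(\rho,u)$ is any weak solution. We first check that the reference vortex may be shifted in time.
\begin{lemma}
\label{shift}
For every $\tau\geq1$, the function $F_\tau-F$ is constant in time.
\end{lemma}
{\bf Proof:} Let $Z=U-U_\tau$ and $D_t=\p_t+u\cdot\n$. We have
$$E_\tau-E=\int m\cdot Z+\frac12\rho\,(|U_\tau|^2-|U|^2).$$
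Both $Z$ and $|U_\tau|^2-|U|^2$ are Schwartz functions vanishing near $K$, and $\dv Z=0$. Using them as test functions, we get
$$\frac d{dt}(E_\tau-E)=\int\rho w\cdot D_tU-\rho w_\tau\cdot D_tU_\tau-S(u):\n Z.$$
Since $w_\tau-w=Z$, this cancels the derivative of the time integrals in $F_\tau-F$.\cqfd

The integrand in time of $F_\tau$ equals $\mu\|\n w_\tau\|^2+(\mu+\lambda)\|\dv u\|^2+R_\tau$, where
\begin{equation}
R_\tau=\int\mu\n U_\tau:\n w_\tau+\rho w_\tau\cdot(w_\tau\cdot\n U_\tau)+\rho w_\tau\cdot(\p_tU_\tau+U_\tau\cdot\n U_\tau).
\label{defR}
\end{equation}
By (\ref{Hbound}) we have $\int\rho d^{-6}\leq C(t+\tau)^{-2}(1+E_\tau)$. Together with (\ref{Ubound}), this gives
\begin{equation}
|R_\tau|\leq\frac\mu2\|\n w_\tau\|^2+\frac C{t+\tau}(1+E_\tau).
\label{Rbound}
\end{equation}
The next result is the compressible version of the logarithmic estimate of Gallay and Maekawa \cite{GM}.
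\begin{proposition}
\label{log}
There is $C_1\geq1$ such that for every good time $s$ and every $t\geq s$,
\begin{equation}
E(t)+\int_s^t\big(\|\n u\|^2+\|\n w\|^2\big)dt'\leq C_1\Big(E(s)+1+\log\frac{1+t}{1+s}\Big).
\label{logest}
\end{equation}
\end{proposition}
{\bf Proof:} Take $\tau=1+t$. By lemma \ref{shift}, (\ref{EI}) and (\ref{Rbound}), for $s\leq t_1\leq t$,
$$E_\tau(t_1)+\frac\mu2\int_s^{t_1}\|\n w_\tau\|^2\leq E_\tau(s)+1+\frac C\tau\int_s^{t_1}(1+E_\tau).$$
Since $t-s\leq\tau$, Gronwall's lemma bounds the left side by $C(1+E_\tau(s))$. By (\ref{Udiff}) and (\ref{Hbound}), at any time $t'$,
$$\int\rho|U-U_\tau|^2\leq C\log\frac{t'+\tau}{t'+1}+C\int H(\rho).$$
Therefore $E_\tau(s)\leq C(E(s)+1+\log\frac{1+t}{1+s})$ and $E(t)\leq C(1+E_\tau(t))$. Finally $\int_s^t\|\n U_\tau\|^2\leq C$ and $\int_s^t\|\n U\|^2\leq C\log\frac{1+t}{1+s}$.\cqfd

For $T\geq3$ we write $\langle f\rangle=\frac1T\int_T^{2T}f\,dt$. The notation $X\preceq X'$ means $X\leq C(\log T)^CX'$. A quantity is called \emph{negligible} if its modulus is at most $CT^{-\delta}$, for some $\delta>0$ depending only on $\gamma$ and $r$.
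\begin{lemma}
\label{averages}
We have $\sup_{[0,2T]}E\preceq1$ and, for $2<\ell<\infty$,
$$\av{\|w\|^2}\preceq1,\qquad\av{\|\n u\|^2+\|\n w\|^2}\preceq T^{-1},\qquad\av{\|(u,w)\|^2_{L^\ell}}\preceq T^{\frac2\ell-1}.$$
Moreover $\av{\|n-w\|_Y^2}$, $\av{\|\rho|u|^2\|_Y}$ and $\av{\int|q|(|u|^2+|w|^2)}$ are negligible.
\end{lemma}
{\bf Proof:} The first bounds follow from (\ref{logest}) with $s=0$, from (\ref{wL2}), from the inequality $\|w\|_{L^\ell}\leq C\|w\|^{2/\ell}\|\n w\|^{1-2/\ell}$, and from (\ref{Ubound}). Next, $q1_{\rho\leq2}$ is $\preceq1$ in $L^2\cap L^\infty$, and $\rho1_{\rho>2}$ is $\preceq1$ in $L^1\cap L^\gamma$. Define $\ell>2$ by $\frac1r=\frac1{\min(\gamma,2)}+\frac1\ell$. H\"older's inequality gives, on $[T,2T]$,
$$
\begin{aligned}
&\|qu\|_Y\preceq\|u\|_{L^4}+\|u\|_{L^\ell},\qquad\|\rho|u|^2\|_Y\preceq\|u\|_{L^4}^2+\|u\|^2_{L^{2\ell}},\\
&\int|q|(|u|^2+|w|^2)\preceq\|(u,w)\|_{L^4}^2+\|(u,w)\|_{L^{2\gamma'}}^2.
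\end{aligned}
$$
We conclude by noting that $n-w=qu-\zeta\Theta(t+1)$ and $\|\zeta\Theta(t+1)\|\leq C/T$.\cqfd

We finally write the momentum equation on the whole plane. Let $\Sigma=\rho u\otimes u-S(u)$.
\begin{lemma}
\label{momentum}
Let $\phi$ be a vector field such that, locally in time, $\phi\in L^\infty(W^{1,\ell})$ for all $\ell\in[2,\infty)$, $\dv\phi\in L^\infty(L^\infty)$, and $\p_t\phi,\p_t\cC\phi\in L^2(Y')$. Then in $\mathcal D'(0,\infty)$,
\begin{equation}
\begin{aligned}
\frac d{dt}\int(n\cdot\phi-m\cdot\cC\phi)={}&\int\Big(n\cdot\p_t\phi+\tilde p\,\dv\phi+\big(\Sigma+\mu\n\Theta(t+1)\big):\n\phi\Big)\\
&-\int\big(m\cdot\p_t\cC\phi+\Sigma:\n\cC\phi\big).
\end{aligned}
\label{mom}
\end{equation}
\end{lemma}
{\bf Proof:} We test the momentum equation with $\phi-\cC\phi$, subtract the heat equation for $\Theta(t+1)$ tested with $\phi$, and use (\ref{Cbound}). To justify this, note that locally in time $n\in L^2(Y)$, $\Sigma\in L^1(Y)$ and $p\in L^\infty(L^1+L^2)$, by the H\"older inequalities of lemma \ref{averages}. Thus all terms pass to the limit when we mollify $\phi$ in time and cut it off at spatial infinity. On a bounded set, $p\in L^{r_0}$, and we use the density of test functions in $W_0^{1,\ell}$ for large $\ell$.\cqfd

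\section{The proof of theorem \ref{theo1}}
\label{section4}
\subsection{Strategy of the proof}
For comparison, let us recall the idea of \cite{Ha}, which is related to the effective flux of Hoff \cite{Ho} and Lions \cite{L}. Let $\nu=2\mu+\lambda$, and let $v$ be a gradient field with $\dv v=p$. Then $\dv S(u)-\n P=\dv S(u-v/\nu)$. The effective velocity $u-v/\nu$ therefore solves a parabolic equation without pressure, in which $\p_tv$ is computed from the mass equation. The part $p/\nu$ of $\dv u$ then damps the density. This change of unknown is useful only in high frequencies.

Parabolic regularity is not available for weak solutions. We work with $\int\rho u\cdot v$, which also appears as the cross term in the kinetic energy of the effective velocity, and whose time derivative contains the square of the pressure. As in the pressure estimates of \cite{L,FNP}, the source of $v$ is truncated at large densities. We also separate low and high frequencies: on $[T,2T]$ we place the boundary at
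$$g=\kappa/\sqrt T,$$
as in the Fourier splitting method of Schonbek \cite{S} and Wiegner \cite{Wi}. The small parameter $\kappa$ will be adapted to the size of the energy.

Sections \ref{sectionlow} and \ref{sectionhigh} treat the two regimes. In section \ref{sectionconv} we bound $E$ and pass to the limit in (\ref{scaling}), following the rescaling approach of \cite{Ca}. The existence of weak solutions is proved last.

\subsection{A linear model in low frequencies}
\label{sectionlow}
Let $0<g\leq1$. We set $A_g=\Pi_gq$, and we define $N_g(t)\in L^2$ by
$$\int N_g\cdot\phi=\int\big(n\cdot\Pi_g\phi-m\cdot\cC\Pi_g\phi\big)\qquad\mbox{for all }\phi\in L^2.$$
Both functions have frequencies in $\{|\xi|\leq g\}$ and are weakly continuous in time.
\begin{proposition}
\label{low}
We have $\|N_g-\Pi_gn\|\leq Cg(1+E)$ and
\begin{equation}
\p_tA_g+\dv N_g=f_1,\qquad\p_tN_g+c^2\n A_g=f_2,
\label{acoustic}
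\end{equation}
with
\begin{equation}
\|(f_1,f_2)\|\leq C\Big(g^2(1+E)+g\|\n u\|+\frac g{\sqrt{1+t}}+g(1+E)\|\n u\|^2\Big).
\label{source}
\end{equation}
Moreover, if $M\geq1+\sup_{[0,t]}E$ and $y=g\sqrt{M(1+t)}$, then
\begin{equation}
\|\Pi_g(q,n)(t)\|\leq C\big(\eta(g)+y+y^2\big).
\label{lowest}
\end{equation}
\end{proposition}
{\bf Proof:} Let $\phi=\Pi_g\phi$ with $\|\phi\|\leq1$. Bernstein's inequalities and (\ref{Cbound}) give
$$\|\n\phi\|\leq g,\qquad\|\n\phi\|_{L^\infty}\leq Cg^2,\qquad\|\cC\phi\|_{L^\infty}+\|\n\cC\phi\|_{Y'}\leq Cg.$$
Since $\|m\|_{L^1(B)}\leq C(1+E)$, the first claim follows. The mass equation reads $\p_tq+\dv n=0$, so $f_1=\dv(N_g-\Pi_gn)$ has norm at most $Cg^2(1+E)$. By (\ref{mom}),
$$\int f_2\cdot\phi=\int(\tilde p-c^2q)\dv\phi+\big(\Sigma+\mu\n\Theta(t+1)\big):\n\phi-\Sigma:\n\cC\phi.$$
The pressure term is at most $Cg^2(1+E)$. We have $\rho|u|^2\leq C(\rho|w|^2+H(\rho)+|U|^2)$ and $\||U|^2\|\leq C(1+t)^{-1/2}$, so the convection term is at most $Cg^2E+Cg(1+t)^{-1/2}$. The viscous terms are at most $Cg(\|\n u\|+(1+t)^{-1/2})$. The remaining term $\rho u\otimes u:\n\cC\phi$ is estimated by (\ref{local}). This proves (\ref{source}).

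For (\ref{lowest}) we may assume $M=1+\sup_{[0,t]}E$, so that $M\leq C\log(2+t)$. By (\ref{logest}), the integral of $\|\n u\|^2$ is at most $CM$ on any subinterval of $[0,t]$ where $1+t'$ at most doubles. The Cauchy--Schwarz inequality and a geometric summation then give $\int_0^t\|\n u\|\leq C\sqrt{M(1+t)}$. Also $M\int_0^t\|\n u\|^2\leq C\log^2(2+t)\leq C\sqrt{1+t}$. Hence
$$\int_0^t\|(f_1,f_2)\|\leq C(y+y^2).$$
The homogeneous system (\ref{acoustic}) preserves $c^2\|A_g\|^2+\|N_g\|^2$. Duhamel's formula gives (\ref{lowest}), because $\|N_g-\Pi_gn\|\leq CgM\leq Cy$ on $[0,t]$.\cqfd

\subsection{The pressure multiplier in high frequencies}
\label{sectionhigh}
The following proposition is the core of the proof.
\begin{proposition}
\label{high}
Let $T\geq3$, $1/\log T\leq\kappa\leq1$ and $M\geq1+\sup_{[0,2T]}E$. Then there is a good time $s\in(T,2T)$ such that
\begin{equation}
E(s)\leq C\Big(\kappa^2M+\kappa^4M^2+\frac1{\kappa^2}\int_T^{2T}\|\n w\|^2dt+\eta(T^{-\frac12})^2+T^{-\delta}\Big).
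\label{split}
\end{equation}
The constants $C$ and $\delta>0$ do not depend on $T$, $\kappa$ or $M$.
\end{proposition}
{\bf Proof:} Let $g=\kappa/\sqrt T$, so that $g^{-1}\preceq\sqrt T$. Let $X$ denote the expression in parentheses in (\ref{split}), with $\delta$ small enough. Fix $\psi_0\in C_c^\infty(1,2)$, nonnegative with integral $1$, and put $\psi(t)=\psi_0(t/T)$. Since $\langle\psi\rangle=1$, it suffices to prove that $\langle\psi E\rangle\leq CX$. By (\ref{lowest}),
\begin{equation}
\sup_{[T,2T]}\|\Pi_g(q,n)\|^2+g^{-2}\av{\|\n w\|^2}\leq CX.
\label{X}
\end{equation}

\emph{The kinetic energy.} We have $\|w\|\leq\|\Pi_gn\|+C\|n-w\|_Y+g^{-1}\|\n w\|$. Lemma \ref{averages} then gives
\begin{equation}
\av{\|w\|^2}+\av{\textstyle\int\rho|w|^2}\leq CX.
\label{kinetic}
\end{equation}

\emph{The corrector.} Let $b\in C^1([0,\infty))$ be nondecreasing, equal to $P(\rho)-P(1)$ for $\rho\leq2$ and constant for $\rho\geq3$. We set
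$$\beta=b(\rho),\qquad\tilde\beta=\rho b'(\rho)-b(\rho),\qquad\beta_g=\chi(D/g)\beta,\qquad v=\cG\beta.$$
The functions $\beta$ and $\tilde\beta$ are bounded, $\beta=0$ on $K$, and
$$\beta^2\leq CH(\rho),\qquad H(\rho)\leq Cp\beta.$$
In particular $\|\beta\|_{L^2\cap L^\infty}\preceq1$ on $[T,2T]$. By (\ref{renorm}), and since $\dv u=\dv w$,
\begin{equation}
\dv v=\beta-\beta_g,\qquad\p_tv=-\cG\dv(\beta u)-\cG(\tilde\beta\dv w).
\label{dtv}
\end{equation}
From (\ref{Gbound}) we deduce
\begin{equation}
\begin{aligned}
&\|\n v\|_{Y'}\preceq1,\qquad\|v\|_{Y'}\preceq T^{\frac12},\qquad\|v\|_{W^{1,r'}}\preceq T^{\frac14},\\
&\|\cG\dv(\beta u)\|_{Y'}\preceq\|u\|_{L^4}+\|u\|_{L^{r'}},\qquad\|\cG(\tilde\beta\dv w)\|_{Y'}\leq Cg^{-1}\|\n w\|.
\end{aligned}
\label{vbound}
\end{equation}
If $K\neq\emptyset$ we also need $\p_t\cC v$. We have $\dv(\zeta v)=\n\zeta\cdot v+\zeta\beta-\zeta\beta_g$. Equation (\ref{renorm}) holds across $\p\Omega$, and $W^{1,r}(\Omega_0)\subset L^2(\Omega_0)$. Hence the norms of $\p_t(\zeta\beta)$ in $(W^{1,r}(\Omega_0))'$ and of $\p_t\beta_g$ in $L^{r'}$ are at most $C(\|u\|_{L^{r'}}+\|\n w\|)$. The properties of $\mathcal B$, together with (\ref{Gbound}) and (\ref{dtv}), give
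\begin{equation}
\|\cC v\|_{W^{1,r'}}\preceq T^{\frac14},\qquad\|\p_t\cC v\|_{L^{r'}}\preceq\|u\|_{L^{r'}}+T^{\frac14}\|\n w\|.
\label{Cv}
\end{equation}

\emph{The potential energy.} We may now apply lemma \ref{momentum} with $\phi=v$. Multiplying by $\psi$ and averaging, we find
$$\av{\psi\textstyle\int\tilde p\,\dv v}=I_1+I_2+I_3+I_4,$$
where
$$
\begin{aligned}
I_1&=-\av{\psi'\textstyle\int n\cdot v},\qquad I_2=-\av{\psi\textstyle\int n\cdot\p_tv},\\
I_3&=-\av{\psi\textstyle\int(\Sigma+\mu\n\Theta(t+1)):\n v},\\
I_4&=\av{\textstyle\int\psi'\,m\cdot\cC v+\psi\,m\cdot\p_t\cC v+\psi\,\Sigma:\n\cC v}.
\end{aligned}
$$
We estimate these terms with lemma \ref{averages}, which gives in particular $\langle\|n\|_Y^2\rangle\preceq1$. Since $|\psi'|\leq C/T$, (\ref{vbound}) gives $|I_1|\preceq T^{-1/2}$. The term $I_3$ is negligible, because
$$|I_3|\preceq\av{\|\rho|u|^2\|_Y+\|\n u\|}+T^{-\frac12}.$$
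By (\ref{local}) and (\ref{Cv}), $|I_4|\preceq T^{-1/4}$. In $I_2$, the contribution of $\cG\dv(\beta u)$ is negligible by (\ref{vbound}). So is the pairing of $n-w$ with $\cG(\tilde\beta\dv w)$, since $g^{-2}\langle\|\n w\|^2\rangle\preceq1$. What remains of $I_2$ is at most
$$C\av{\|w\|\,g^{-1}\|\n w\|}\leq CX,$$
by (\ref{X}) and (\ref{kinetic}).

On the left side we have
$$\int\tilde p\,\dv v=\int p\beta-c^2\int q\beta_g-\int(\tilde p-c^2q)\beta_g.$$
The last integral is $\preceq\|\beta_g\|_{L^\infty}\leq Cg\|\beta\|$, hence negligible. The second one is at most $\|\Pi_gq\|\,\|\beta\|$ in modulus. As $\|\beta\|^2\leq C\int p\beta$, Young's inequality and (\ref{X}) give $\av{\psi\int p\beta}\leq CX$. Therefore $\av{\psi\int H(\rho)}\leq CX$, and with (\ref{kinetic}) the proof is complete.\cqfd

\subsection{Proof of the convergence}
\label{sectionconv}
\subsubsection*{Uniform bounds}
We claim that
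\begin{equation}
\sup_{t\geq0}E(t)\leq C,\qquad\sup_{t>0}\int_t^{2t}\big(\|\n u\|^2+\|\n w\|^2\big)dt'\leq C.
\label{uniform}
\end{equation}
Let $L\geq E(0)+2$ be a large integer. We construct good times $0=s_0<s_1<\dots$ such that
$$E(s_k)\leq L,\qquad e^L(1+s_k)\leq s_{k+1}\leq t_k:=e^{2L}(1+s_k)-1.$$
Assume that $s_0,\dots,s_k$ are constructed. The intervals $[s_j,t_j]$, $j\leq k$, cover $[0,t_k]$. Proposition \ref{log} therefore gives
$$\sup_{[0,t_k]}E\leq4C_1L,\qquad\int_{s_k}^{t_k}\|\n w\|^2\leq4C_1L.$$
The interval $[e^L(1+s_k),t_k]$ contains $L$ consecutive intervals of the form $[T,2T]$. On one of them, $\int_T^{2T}\|\n w\|^2\leq4C_1$. We apply proposition \ref{high} to this interval with
$$M=5C_1L,\qquad\kappa=L^{-1/3},$$
which is allowed because $\log T\geq L$. We obtain a good time $s_{k+1}\in(T,2T)$ with
$$E(s_{k+1})\leq CL^{2/3},$$
where $C$ depends neither on $L$ nor on $k$. If $L$ was chosen large enough, this is at most $L$, and the induction proceeds. Since $s_k\to\infty$, we get $E\leq4C_1L$ for all times. The second bound in (\ref{uniform}) then follows from (\ref{logest}).

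\subsubsection*{Compactness arguments}
We rescale $w$, $U$ and $n$ like the velocity in (\ref{scaling}). This preserves the $L^2$ norm in space. Let $J$ be a compact interval of $(0,\infty)$. By (\ref{uniform}) and (\ref{wL2}),
\begin{equation}
\int_t^{2t}\|\n w^T\|^2\leq C,\qquad\|w^T(t)\|^2\leq C+\frac CT\|\n w^T(t)\|^2,
\label{scaled}
\end{equation}
so $w^T$ is bounded in $L^2(J;H^1)$. We show that it is relatively compact in $L^2(J;L^2_{loc})$ as $T\to\infty$. As in \cite{DG}, we use the dispersion of sound waves.

Fix $\kappa\geq1$, let $g=\kappa/\sqrt T\leq1$, and let $A^T$, $N^T$ be obtained from $A_g$, $N_g$ by the same rescaling. They are bounded in $L^\infty(J;L^2)$, with frequencies in $\{|\xi|\leq\kappa\}$. By (\ref{acoustic}) and (\ref{source}),
$$\p_tA^T+\sqrt T\dv N^T=f_1^T,\qquad\p_tN^T+c^2\sqrt T\,\n A^T=f_2^T,$$
$$\|(f_1^T,f_2^T)\|\leq C\big(\kappa^2+\kappa\|\n u^T\|+\kappa t^{-\frac12}+\kappa T^{-\frac12}\|\n u^T\|^2\big).$$
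The sources are thus bounded in $L^1(J;L^2)$. Hence $\p_t\mathbb PN^T$ is bounded in $L^1(J;L^2)$, and $\mathbb PN^T$ is relatively compact in $L^2(J;L^2_{loc})$ by the Aubin--Lions--Simon lemma.

Next, the function $z=cA^T+i|D|^{-1}\dv N^T$ solves $\p_tz-ic\sqrt T|D|z=f$, with $f$ bounded in $L^1(J;L^2)$. Moreover $\mathbb QN^T=-\operatorname{Im}(\n|D|^{-1}z)$. Lemma \ref{wave} in the appendix, with Duhamel's formula and Minkowski's inequality, gives
$$\sup_x\|\mathbb QN^T(\cdot,x)\|_{L^2(J)}\leq C_{\kappa,J}\,T^{-1/4}.$$
Finally, lemma \ref{averages}, proposition \ref{low} and (\ref{scaled}) give
$$\limsup_{T\to\infty}\|w^T-N^T\|_{L^2(J;L^2)}\leq C_J/\kappa.$$
Since $\kappa$ is arbitrary, the compactness follows.

Let $\bar w$ be the limit of $w^T$ along a sequence $T\to\infty$, strongly in $L^2_{loc}((0,\infty)\times\R^2)$, and let $\bar u=\Theta+\bar w$. By (\ref{scaled}),
\begin{equation}
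\bar w\in L^\infty(0,\infty;L^2),\qquad\int_t^{2t}\|\n\bar w\|^2\leq C\quad\mbox{for all }t>0.
\label{limit}
\end{equation}
We have $\int H(\rho^T)\leq C/T$, and lemma \ref{averages} gives
\begin{equation}
\int_J\int|\rho^T-1|\,\big(|u^T|^2+|w^T|^2\big)\to0.
\label{rho1}
\end{equation}
Therefore $\rho^T\to1$, $\rho^Tu^T\to\bar u$ and $\rho^Tu^T\otimes u^T\to\bar u\otimes\bar u$ in $L^1_{loc}$. The mass equation gives $\dv\bar u=0$. The momentum equation gives the weak form of $(NS)$ for divergence free test fields which vanish near $x=0$. By (\ref{limit}) and lemma \ref{point} in the appendix, it holds for all divergence free test fields.

Lastly, for every $\kappa>0$, (\ref{lowest}) and lemma \ref{averages} give in the limit
$$\|\Pi_\kappa\bar w(t)\|\leq C(\kappa\sqrt t+\kappa^2t).$$
Together with (\ref{limit}), this shows that $\bar w(t)\rightharpoonup0$ in $L^2$ as $t\to0$.

\subsubsection*{Identification of the limit}
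We use the following theorem of Gallay and Wayne \cite{GW} (see also \cite{GGL}).

\medskip\noindent
\emph{Let $\omega\in C((0,\infty);L^1\cap L^\infty(\R^2))$ solve $\p_t\omega+\bar u\cdot\n\omega=\mu\Delta\omega$, where $\bar u$ is given by the Biot--Savart law. If $\omega$ is bounded in $L^1$ and $\omega(t)\rightharpoonup\alpha\delta_0$ as $t\to0$, then $\omega=\curl\Theta$.}
\medskip

We must check that $\omega=\curl\bar u$ is bounded in $L^1$. On compact intervals of $(0,\infty)$, the field $\bar w$ is a Leray solution of $(NS)$ perturbed by the smooth field $\Theta$, which is bounded with all its derivatives. By the standard two-dimensional theory \cite{Te}, $\bar w\in C((0,\infty);H^k)$ for all $k$. The vorticity equation then shows that $\|\omega(t)\|$ is nonincreasing. With (\ref{limit}) and Ladyzhenskaya's inequality, we get
$$\|\omega(t)\|\leq Ct^{-1/2},\qquad\|\bar u(t)\|_{L^4}\leq Ct^{-1/4}.$$
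We write Duhamel's formula from a time $s>0$ and let $s\to0$. Since $\bar w(s)\rightharpoonup0$ and $\|\bar u\omega(t')\|_{L^{4/3}}\leq Ct'^{-3/4}$, we obtain
\begin{equation}
\omega(t)=\curl\Theta(t)-\int_0^t\dv e^{\mu(t-t')\Delta}(\bar u\omega)(t')\,dt'.
\label{duhamel}
\end{equation}
It follows first that
$$\|\omega(t)\|_{L^{4/3}}\leq Ct^{-\frac14}+C\int_0^t(t-t')^{-\frac12}t'^{-\frac34}dt'\leq Ct^{-\frac14}.$$
Hence $\|\bar u\omega(t')\|_{L^1}\leq Ct'^{-1/2}$. Using (\ref{duhamel}) again, we see that $\omega$ is bounded and continuous on $(0,\infty)$ with values in $L^1$. It tends to $\alpha\delta_0$ as $t\to0$ in the sense of distributions, hence weakly as a measure. The field $\bar u$ is divergence free and belongs to $L^4$, so it is given by the Biot--Savart law.

The theorem applies and gives $\bar w=0$. As the sequence was arbitrary,
\begin{equation}
w^T\to0\quad\mbox{in }L^2_{loc}((0,\infty)\times\R^2)\quad\mbox{as }T\to\infty.
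\label{locconv}
\end{equation}

\subsubsection*{Convergence of the energy}
Fix $\Lambda>1$ and let $J=[1,\Lambda]$. We first show that the remainder (\ref{defR}) satisfies
\begin{equation}
\int_T^{\Lambda T}|R|\,dt\to0.
\label{Rsmall}
\end{equation}
In the rescaled variables, this integral is at most a constant times
$$\int_J\Big(\|\n(U^T-\Theta)\|\,\|\n w^T\|+\int|\Delta\Theta|\,|w^T|+\int\frac{\rho^T|w^T|^2}{(1+|x|)^2}+\int\frac{\rho^T|w^T|}{(1+|x|)^3}\Big)dt.$$
The first term tends to $0$ by (\ref{Udiff}), and the second by (\ref{scaled}) and (\ref{locconv}). The function $\rho^T|w^T|^2$ is bounded in $L^\infty(J;L^1)$, and it tends to $0$ in $L^1(J;L^1_{loc})$ by (\ref{rho1}) and (\ref{locconv}). This handles the third term. The fourth follows from the third by the Cauchy--Schwarz inequality, since $\int\rho^T(1+|x|)^{-4}\leq C$.

By (\ref{EI}) and (\ref{Rsmall}), uniformly for good times $s$ and $T\leq s\leq t\leq\Lambda T$,
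\begin{equation}
E(t)+\mu\int_s^t\|\n w\|^2\leq E(s)+o(1)\qquad\mbox{as }T\to\infty.
\label{almost}
\end{equation}
Now fix $\kappa\in(0,1]$ and an integer $k\geq1$, and take $\Lambda=2^{k+1}$. Applying (\ref{almost}) from a good time in $[T,2T]$, we get $\int_{2T}^{\Lambda T}\|\n w\|^2\leq C$ for large $T$, with $C$ independent of $k$. On one of the $k$ intervals $[2^jT,2^{j+1}T]$, $1\leq j\leq k$, this integral is at most $C/k$. Proposition \ref{high} and (\ref{uniform}) give a good time $s$ in that interval with
$$E(s)\leq C\Big(\kappa^2+\frac1{k\kappa^2}\Big)+o(1).$$
By (\ref{almost}), $E(\Lambda T)$ satisfies the same bound. We let successively $T\to\infty$, $k\to\infty$ and $\kappa\to0$, and we obtain $E(t)\to0$. Then (\ref{almost}) gives $\int_T^{2T}\|\n w\|^2\to0$. By (\ref{Udiff}) and (\ref{Hbound}) we may replace $U$ by $\Theta$, which proves (\ref{conv1}) and (\ref{conv2}).

\subsection{Proof of the existence}
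We use two results of the Lions--Feireisl theory, valid for $\gamma>1$ in dimension two (see \cite{L,FNP,F}, and \cite[Chapter 7]{NS} for the method of invading domains).
\begin{itemize}
\item[(a)] In a smooth bounded domain, data of finite energy generate a global renormalized weak solution with the no-slip condition. It satisfies the energy inequality from the initial time.
\item[(b)] Let $(\rho^j,u^j)$ be such solutions, in domains exhausting $\Omega$, with the same initial density at time $t_0$. Assume that, on bounded sets, $\rho^j|u^j|^2+P(\rho^j)$ is bounded in $L^\infty(L^1)$ and $u^j$ in $L^2(H^1)$. Then $P(\rho^j)$ is locally bounded in $L^{r_0}$ up to $\p\Omega$, for some $r_0(\gamma)>1$. Along a subsequence, $u^j$, $\rho^j$, $\rho^ju^j$ and $\rho^ju^j\otimes u^j$ converge weakly on bounded sets to $u$, $\rho$, $\rho u$ and $\rho u\otimes u$, the density and the momentum locally uniformly in time. The limit satisfies (\ref{renorm}), and $\rho$ is continuous in time with values in $L^1_{loc}$. Finally, if a bar denotes a weak limit, the defect $\vartheta=\overline{\rho\log\rho}-\rho\log\rho\geq0$ satisfies
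\begin{equation}
\int\vartheta(t)\varphi\leq\int_{t_0}^t\int\vartheta\,u\cdot\n\varphi\qquad\mbox{for }0\leq\varphi\in C_c^\infty(\R^2).
\label{defect}
\end{equation}
\end{itemize}

\subsubsection*{Construction of approximate solutions}
Let data with $E(t_0)<\infty$ be given at a time $t_0\geq0$. For large $j$, set $\Omega^j=\Omega\cap\{|x|<j\}$ and $U^j=\chi(x/j)U$. The field $U^j$ is divergence free and satisfies (\ref{Ubound}) uniformly in $j$. Let $(\rho^j,u^j)$ be given by (a) in $\Omega^j$, with initial density $\rho(t_0)$ and initial momentum $m(t_0)-\rho(t_0)(U-U^j)(t_0)$.

Define $E^j$ and $F^j$ like $E$ and $F$, with $\Omega^j$ and $U^j$ in place of $\Omega$ and $U$, the time integral starting at $t_0$. The computation of lemma \ref{shift}, made with the two reference fields $0$ and $U^j$, turns the energy inequality into
\begin{equation}
F^j(t)\leq E^j(t_0)\leq E(t_0)\qquad\mbox{for all }t\geq t_0.
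\label{EIj}
\end{equation}
By (\ref{Rbound}), (\ref{wL2}) and Gronwall's lemma, $E^j$ is bounded, and $w^j=u^j-U^j$ is bounded in $L^2(H^1)$, on bounded time intervals. So (b) applies.

\subsubsection*{Passage to the limit}
We have $\vartheta\leq\overline{\rho\log\rho-\rho+1}$, and both $\rho\log\rho-\rho+1$ and its $r$-th power are at most $CH(\rho)$. Hence $\vartheta\in L^\infty(L^r)$ locally in time. In (\ref{defect}) take $\varphi=\chi(x/R)$. This function is radial, so $u\cdot\n\varphi=w\cdot\n\varphi$. Since $w\in L^2(L^{r'})$, the right side is $O(1/R)$. Thus $\vartheta=0$, the densities converge strongly in $L^1_{loc}$, and the limit solves (\ref{CNS}).

In (\ref{EIj}), the energy and the dissipation are weakly lower semicontinuous. The three terms of (\ref{defR}) converge after integration in time. Indeed $\n U^j\to\n U$ in $L^2$, and the tails of the other two terms are uniformly small by (\ref{Ubound}). We have therefore constructed a solution on $[t_0,\infty)$ with properties 1 and 2 of definition \ref{weak}, and with $F(t)\leq F(t_0)$ for all $t\geq t_0$.

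\subsubsection*{The energy inequality}
Start with $t_0=0$. Given the solution issued from $t_k$, let
$$t_{k+1}=\inf\Big\{t\geq t_k:\ F(t)+\frac1{1+t}\leq F(t_k)\Big\}.$$
The function $F$ is lower semicontinuous, because $E$ is a convex functional of the weakly continuous pair $(\rho,m)$. So the set above is closed, and it does not contain $t_k$. If it is empty, we stop. Otherwise $t_{k+1}>t_k$ belongs to it, and we replace the solution after $t_{k+1}$ by one issued from $(\rho,m)(t_{k+1})$.

All these glued solutions satisfy $F(t)\leq F(0)$. By (\ref{Rbound}) and Gronwall's lemma, $F$ is then bounded from below on bounded time intervals, uniformly in $k$. Since $F(t_{k+1})\leq F(t_k)-(1+t_{k+1})^{-1}$, the times $t_k$ cannot accumulate. We thus obtain a global solution. For $t_k\leq s<t_{k+1}$ and $t\geq s$, it satisfies
$$F(t)\leq F(t_k)<F(s)+\frac1{1+s}.$$
This is (\ref{EI}), and theorem \ref{theo1} is proved.\cqfd

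\section{Proof of corollaries \ref{cor1} and \ref{cor2}}
\label{section5}
\subsection{Proof of corollary \ref{cor1}}
By (\ref{wL2}) and the convergence proved above, $\langle\|w\|^2\rangle\to0$ and $T\langle\|\n w\|^2\rangle\to0$. The Gagliardo--Nirenberg and H\"older inequalities give
$$T^{-\frac2\ell}\int_T^{2T}\|w\|_{L^\ell}^2\leq C\av{\|w\|^2}^{\frac2\ell}\Big(T\av{\|\n w\|^2}\Big)^{1-\frac2\ell}\to0.$$
With (\ref{Udiff}) and (\ref{conv2}), this proves the first statement.

Next, $\|\n\Theta(t)\|^2=\alpha^2/(8\pi\mu t)$, and the contribution of $K$ to this integral is $O(t^{-2})$. So (\ref{conv2}) gives
$$\int_T^{2T}\!\!\int_\Omega S(u):\n u\,dx\,dt\to\frac{\alpha^2\log2}{8\pi}.$$
The second statement follows by summing over dyadic intervals.\cqfd

\subsection{Proof of corollary \ref{cor2}}
The solution exists, is unique, and satisfies the energy equality (see \cite{GM,IKL}). In our notation, $\rho=1$, $q=0$, $E=\frac12\|w\|^2$ and $F$ is constant. We follow sections \ref{section3} and \ref{section4}, using only divergence free test fields.

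If $\dv\phi=0$, then $\phi-\cC\phi$ is divergence free and vanishes on $K$. Hence (\ref{mom}) holds for such $\phi$, with no pressure term. Lemmas \ref{shift} and \ref{averages} and proposition \ref{log} are unchanged. In proposition \ref{low} we replace $N_g$ by $\mathbb PN_g$. Since $\dv n=0$, we still have $\|\mathbb PN_g-\Pi_gn\|\leq Cg(1+E)$. System (\ref{acoustic}) becomes $\p_t\mathbb PN_g=f_2$, with the same bound (\ref{source}), and (\ref{lowest}) follows. Proposition \ref{high} reduces to the estimate (\ref{kinetic}) of the kinetic energy. Section \ref{sectionconv} then applies as written, with no acoustic component.\cqfd

\section{Appendix}
We prove here the two classical facts used in the compactness argument. The first is a local energy decay estimate for the wave group.
\begin{lemma}
\label{wave}
If $f\in L^2(\R^2)$ has frequencies in $\{|\xi|\leq\kappa\}$ and $\sigma>0$, then
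$$\sup_x\int_\R\big|e^{i\sigma t|D|}f(x)\big|^2dt\leq C\kappa\sigma^{-1}\|f\|^2.$$
\end{lemma}
{\bf Proof:} By a change of time variable we may take $\sigma=1$. In polar coordinates, $e^{it|D|}f(x)$ is a constant multiple of
$$\int_0^\kappa e^{it\varrho}h(\varrho)\,d\varrho,\qquad h(\varrho)=\varrho\int_{S^1}e^{i\varrho x\cdot\theta}\hat f(\varrho\theta)\,d\theta.$$
By Plancherel's theorem in $t$ and the Cauchy--Schwarz inequality in $\theta$, its squared norm in $L^2(\R)$ is at most $C\int|\xi|\,|\hat f(\xi)|^2d\xi$.\cqfd

The second says that a point is invisible to the weak formulation. It is also the basis of the small obstacle limit in \cite{ILN}.
\begin{lemma}
\label{point}
Every divergence free field $\phi\in C_c^\infty(\R^2)$ is the limit in $H^1$ of smooth divergence free fields which vanish near $0$ and are supported in a fixed ball.
\end{lemma}
{\bf Proof:} Write $\phi=\n^\perp h$ with $h$ smooth and $h(0)=0$. Let $\theta\in C^\infty(\R)$ equal $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For small $\varepsilon>0$, set $\theta_\varepsilon(x)=\theta(\log|x|/\log\varepsilon)$. This function equals $1$ for $|x|\leq\varepsilon^2$ and $0$ for $|x|\geq\varepsilon$, and $|\n^k\theta_\varepsilon|\leq C|x|^{-k}/|\log\varepsilon|$ for $k=1,2$. Since $|h|\leq C|x|$,
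$$\|\theta_\varepsilon h\|_{H^2}\leq C\varepsilon+C|\log\varepsilon|^{-1/2}.$$
The fields $\n^\perp((1-\theta_\varepsilon)h)$ have the required properties.\cqfd

\end{document}
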